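\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\HH{\mathcal{H}}
\def\eps{\varepsilon}
\newcommand{\I}{{\rm I}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Deg}{{\rm Deg}}
\newcommand{\Sing}{{\rm Sing}}
\newcommand{\dist}{{\rm dist}}

\begin{document}

\title[Generic regularity and its failure]{Obstacle problems for integro-differential operators:\\ Generic regularity and its failure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary of a generic solution to the obstacle problem, for translation invariant operators with kernels comparable to $|y|^{-n-2s}$.

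For every linear or convex operator and almost every $t$, we prove that the free boundary for the obstacle $\varphi-t$ is $C^{1,\alpha}$ outside a closed set of zero $\HH^{n-2}$ measure. In the plane it has no singular points. For nonconvex operators the same holds with $\HH^{n-1}$ in place of $\HH^{n-2}$. Results of this type were available only for the fractional Laplacian.

We then show that singularities cannot always be perturbed away. For every $n\ge3$, $s\in(0,1)$ and $d<n-2$, we construct a convex operator and an \emph{open} set of obstacles for which the singular set has dimension at least $d$. In high dimensions, and for $s<1/3$, we construct a \emph{linear} operator with smooth kernel and an open set of obstacles for which the singular set has positive dimension. Thus the analogue of Schaeffer's conjecture for integro-differential operators is true in the plane and false in general.
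\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The value $u$ of optimally stopping a L\'evy process with generator $L$ and payoff $\varphi$ solves the obstacle problem
\begin{equation}\label{obst}
\min(-Lu,\,u-\varphi)=0\quad\text{in }\R^n,\qquad \lim_{|x|\to\infty}u(x)=0.
\end{equation}
The free boundary $\partial\{u>\varphi\}$ separates the region where one stops from the region where one continues. We consider the class $\mathcal L_0$ of \cite{CS}, which consists of the operators
\[
Lu(x)=\int_{\R^n}\left(\frac{u(x+y)+u(x-y)}2-u(x)\right)K(y)\,dy
\]
with $\lambda|y|^{-n-2s}\le K(y)=K(-y)\le\Lambda|y|^{-n-2s}$, where $s\in(0,1)$.

A free boundary point $x_0$ is \emph{regular} if
\[
\liminf_{r\downarrow0}\,r^{-1-s}\sup_{B_r(x_0)}(u-\varphi)>0,
\]
and \emph{degenerate} otherwise. The free boundary is $C^{1,\alpha}$ near regular points. This is due to Caffarelli, Salsa and Silvestre \cite{CSS} for the fractional Laplacian, to Caffarelli, Ros-Oton and Serra \cite{CRS} for homogeneous kernels, and to Ros-Oton and Weidner \cite{RW} for all of $\mathcal L_0$. Higher regularity was obtained in \cite{AR}.

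These theorems do not say how many points are regular. For a particular smooth obstacle the degenerate set can be very large \cite{FR21}, so one asks what happens for most obstacles. For the Laplacian, Schaeffer \cite{Sch} conjectured that generic free boundaries have no singular points; see \cite{Mon,FRS,Kim}. For the fractional Laplacian the question was taken up in \cite{FR21,FT,CC}, and Carducci and Colombo \cite{CC} proved that almost every solution has no degenerate points when $n\le3$.

The proofs in \cite{FR21,FT,CC} go through the extension to $\R^{n+1}$ and Almgren's frequency formula. For the other operators in $\mathcal L_0$, no bound on the degenerate set of a generic solution seems to be known. Fern\'andez-Real and Ros-Oton ask in \cite[Open question 4.6]{FR} whether this set is small for almost every solution. In this paper we show that
\begin{enumerate}
\item[(i)] for almost every solution it has zero $\HH^{n-2}$ measure, and
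\item[(ii)] it can nevertheless survive all small perturbations of the obstacle.
\end{enumerate}

\subsection{Main results}

The spaces $C^{k,1}(\R^n)$ and $C^4(\R^n)$ consist of functions with finite norm. In the positive results we assume that
\begin{equation}\label{hyp}
\varphi\in C^{2,1}(\R^n),\quad \{\varphi>0\}\subset B_{R_0},\quad\text{and \eqref{obst} has a solution }u_0.
\end{equation}
For $L\in\mathcal L_0$ the last condition is automatic when $n>2s$. By Perron's method, for each $t>0$ there is then a solution $u_t$ with obstacle $\varphi-t$. We denote its free boundary by $\Gamma_t$.

We write $\Deg(u)$ for the set of degenerate points. We write $\Sing(u)$ for the closed set of free boundary points near which the non-contact set is not the epigraph of a $C^{1,\alpha}$ function. Here $\alpha=\alpha(n,s,\lambda,\Lambda)>0$ is the constant of Lemma \ref{osc}.

\begin{thm}\label{th1}
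Let $L\in\mathcal L_0$, and let $\varphi\in C^{3,1}(\R^n)$ satisfy \eqref{hyp}. Then, for almost every $t>0$, we have $\HH^{n-1}(\Gamma_t)<\infty$ and
\begin{itemize}
\item[(i)] if $n\le2$, the set $\Deg(u_t)\cup\Sing(u_t)$ is empty;
\item[(ii)] if $n\ge3$, it has zero $\HH^{n-2}$ measure.
\end{itemize}
\end{thm}

Call a free boundary point $x_0$ \emph{wild} if $u-\varphi\le C|x-x_0|^2$ and every neighborhood of $x_0$ contains infinitely many connected components of $\{u>\varphi\}$. Wild points belong to both $\Deg(u)$ and $\Sing(u)$.

\begin{thm}\label{th2}
Let $s\in(0,\frac13)$ and $n\ge 90/(1-3s)$. There exist $\lambda,\Lambda>0$, an operator $L\in\mathcal L_0$ with $|D^kK(y)|\le C_k|y|^{-n-2s-k}$ for all $k$, and a nonempty open set $\mathcal U\subset C^4(\R^n)$ with the following property. Every $\varphi\in\mathcal U$ satisfies \eqref{hyp}, and the wild points of the solution to \eqref{obst} form a set of positive Hausdorff dimension.
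\end{thm}

The set $\mathcal U$ is a ball centered at a $C^\infty$ obstacle. Hence, for this operator, generic regularity fails among smooth obstacles both in the sense of Baire and in the sense of measure.

\subsection{Fully nonlinear equations}

We also consider \eqref{obst} with $L$ replaced by
\begin{equation}\label{I}
\I u=\inf_b\sup_a\,(L_{ab}u+c_{ab}),\qquad L_{ab}\in\mathcal L_0,\qquad \I0=0.
\end{equation}
We say that $\I$ is \emph{convex} if there is only one index $b$. Regular points were studied in \cite{CRS} for convex operators with homogeneous kernels. The first part of the next result needs neither assumption.

\begin{thm}\label{th3}
Let $\I$ be of the form \eqref{I}, and assume \eqref{hyp}. Then, for almost every $t>0$,
\[
\HH^{n-1}(\Gamma_t)<\infty\qquad\text{and}\qquad \HH^{n-1}(\Sing(u_t))=0.
\]
If in addition $\I$ is convex, $\varphi\in C^{3,1}(\R^n)$ and $n\ge2$, then $\HH^{n-2}(\Sing(u_t))=0$ for almost every $t>0$.
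\end{thm}

The exponent $n-2$ cannot be lowered, even if arbitrary small perturbations of the obstacle are allowed.

\begin{thm}\label{th4}
Let $n\ge3$, $s\in(0,1)$ and $0<d<n-2$. There exist $\lambda,\Lambda>0$, a convex operator \eqref{I}, and a nonempty open set $\mathcal U\subset C^4(\R^n)$ with the following property. Every $\varphi\in\mathcal U$ satisfies \eqref{hyp}, and the wild points of the solution form a set of Hausdorff dimension at least $d$.
\end{thm}

Thus, generic free boundaries are free of singularities for all convex operators if and only if $n\le2$.

\begin{rem}[What remains open]
The kernels in Theorems \ref{th2} and \ref{th4} are not homogeneous, and $\Lambda/\lambda$ is large. We do not know whether singularities can persist for homogeneous kernels in dimension $n\ge3$. We also do not know the smallest dimension in which they can persist for a linear operator.
\end{rem}

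\subsection{Global strategy of the proof}

The positive results are proved by studying the \emph{contact time} $\tau(x)$, the last $t$ for which $u_t$ touches its obstacle at $x$. This is an analogue of the Gittins index \cite{Git}. The idea of treating a monotone family of free boundaries through a single function goes back to Monneau \cite{Mon}. We show that $\tau$ is Lipschitz after a reparametrization, and semiconcave when $\I$ is convex. A Sard type argument then bounds its critical set on almost every level; in the plane, Sard's theorem for such functions is contained in \cite{PZ}.

At a noncritical point we prove that the quotient of the derivatives of $u_t-\varphi+t$ in $x$ and in $t$ is H\"older continuous, with a nonzero limit. This is a boundary Harnack argument in the spirit of \cite{RS}, built on an integral form of \cite[Lemma 6.2]{CRS}. No blow-up is taken.

In the examples the operator is a sum of rescaled copies of one operator of order zero. A \emph{well} is a small component of $\{u>\varphi\}$ on which the effective right hand side is almost a paraboloid. We design the kernel so that a well of the correct depth creates many wells, $\rho$ times smaller and of slightly different depths. An error in the depth is amplified by $\rho^{-2}$ from one scale to the next. But there are many more than $\rho^{-2}$ new wells, and so some of them again have the correct depth.

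This construction is inspired by the counterexamples to Sard's theorem of Whitney \cite{Whi} and Ferry \cite{Fer}. Obtaining robustness from overlapping branches is the idea behind the blenders of \cite{BD}, and a random choice of branches is used for a similar purpose in \cite{MY}. Here the data are smooth, and the equation itself has to generate the structure at every scale.

\subsection{Plan of the paper}

Section \ref{sec2} contains a positivity lemma. We study the contact time in Section \ref{sec3}, and prove Theorems \ref{th1} and \ref{th3} in Section \ref{sec4}. Section \ref{sec5} sets up the examples. Theorem \ref{th4} is proved in Section \ref{sec6}, and Theorem \ref{th2} in Section \ref{sec7}.

\section{A positivity lemma}\label{sec2}

Equations are understood in the viscosity sense of \cite{CS}. We denote by $M^\pm$ the extremal operators of $\mathcal L_0$, and set $\delta U(x,y)=\frac12(U(x+y)+U(x-y))-U(x)$. We use three standard facts about bounded sub- and supersolutions with continuous right hand sides.
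\begin{itemize}
\item[(F1)] If a subsolution (supersolution) is touched from above (below) at $x$ by a $C^2$ function, then the integrals converge absolutely at $x$ and the inequality holds there classically \cite[Lemma 3.3]{CS}.
\item[(F2)] If $\I U_1\ge f_1$ and $\I U_2\le f_2$ in an open set, with $U_1$ and $-U_2$ upper semicontinuous, then $\sup_{a,b}L_{ab}(U_1-U_2)\ge f_1-f_2$ there \cite[Lemma 5.8]{CS}.
\item[(F3)] For a linear operator, continuous viscosity and distributional supersolutions coincide \cite[Chapter 3]{FR}. Hence, if $\I$ is convex, inequalities $\I U\le f$ can be averaged and mollified.
\end{itemize}

We have $u_t\ge0$ by the minimum principle. Moreover, for bounded continuous $U$,
\begin{equation}\label{least}
\I U\le0,\quad U\ge\varphi-t,\quad \liminf_{|x|\to\infty}U\ge0\qquad\Longrightarrow\qquad U\ge u_t.
\end{equation}
Indeed, at a positive maximum of $u_t-U$ we would have $M^+(u_t-U)\ge0$ by (F2), which is impossible for a nonconstant function. It follows from \eqref{least} that $u_t$ has at most the Lipschitz constant of $\varphi$, and that $0\le u_t-u_{t'}\le t'-t$ for $t\le t'$. We set
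\[
v_t=u_t-\varphi+t,\qquad \Omega_t=\{v_t>0\}.
\]
The function $v_t(x)$ is Lipschitz in $(x,t)$ and nondecreasing in $t$. By (F2), there is $K_0$ such that
\begin{equation}\label{diff}
M^-\bigl(v_{t'}(\cdot+h)-v_t\bigr)\le K_0|h|\quad\text{in }\Omega_t,\qquad\text{for all }t,t'\ge0,\ h\in\R^n.
\end{equation}

We will measure functions with the norms
\[
[f]_{x_0,r}=\int_{\R^n}\frac{|f(y)|}{(r+|y-x_0|)^{n+2s}}\,dy.
\]
The next lemma combines the local boundedness estimate of \cite[Theorem 5.1]{CS3} with the argument of \cite[Lemma 6.2]{CRS}.

\begin{lem}\label{pos}
There is $c_0=c_0(n,s,\lambda,\Lambda)\in(0,1)$ with the following property. Let $Z$ be bounded and continuous, and let $K\ge0$. If
\[
M^-Z\le K\ \text{ in }\{Z<0\}\cap B_r(x_0)\qquad\text{and}\qquad [Z^-]_{x_0,r}+K\le c_0[Z^+]_{x_0,r},
\]
then $Z\ge0$ in $B_{r/2}(x_0)$.
\end{lem}

\begin{proof}
By scaling we take $x_0=0$ and $r=1$, and we drop the subscripts.

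\emph{Step 1.} We bound $Z^-$ in $B_{3/4}$. Suppose that $(1-|x|^2)^nZ^-(x)$ has a positive maximum over $B_1$ at $z$. Set $d=1-|z|^2$ and $H=Z^-(z)$. Then $\delta Z(z,y)\ge-CH|y|^2/d^2$ for $|y|\le d/4$, while for all $y$
\[
\delta Z(z,y)\ge H-\tfrac12\bigl(Z^-(z+y)+Z^-(z-y)\bigr).
\]
We use both bounds to estimate $(\delta Z)^-$. We use the second one on $\{\theta d<|y|<1\}$, with $\theta\le1/4$, to estimate $(\delta Z)^+$. This gives
\[
K\ge M^-Z(z)\ge cH(\theta d)^{-2s}-CHd^{-2s}-C_\theta\,d^{-n-2s}[Z^-].
\]
Fixing $\theta$ small, we get $Hd^n\le C(K+[Z^-])$. Hence $Z\ge-\eps$ in $\overline{B_{3/4}}$, where $\eps=C(K+[Z^-])$.

\emph{Step 2.} Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=0$ in $B_{1/2}$ and $\zeta=1$ outside $B_{5/8}$. If $Z$ is negative somewhere in $B_{1/2}$, then $Z+\eps\zeta$ has a negative minimum over $\overline{B_{3/4}}$ at some $z\in B_{5/8}$. Since $Z(z)<0$, we have
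\[
\int\frac{(\delta Z(z,y))^-}{|y|^{n+2s}}\,dy\le C\eps,\qquad
\int\frac{(\delta Z(z,y))^+}{|y|^{n+2s}}\,dy\ge\int\frac{\delta Z(z,y)\,dy}{(1+|y|)^{n+2s}}\ge c[Z^+]-C[Z^-].
\]
Now $M^-Z(z)\le K$ gives $[Z^+]\le C(K+[Z^-])$, which is a contradiction if $c_0$ is small.
\end{proof}

Applying the lemma to $U-cr^{2s}[U]_{x_0,r}$ with $c$ small, we recover the weak Harnack inequality: if $U\ge0$ in $\R^n$ and $M^-U\le0$ in $B_r(x_0)$, then
\begin{equation}\label{wH}
U\ge c\,r^{2s}[U]_{x_0,r}\quad\text{in }B_{r/2}(x_0).
\end{equation}

\section{The contact time and its critical points}\label{sec3}

Define
\[
\tau(x)=\sup\bigl(\{0\}\cup\{t>0:\ v_t(x)=0\}\bigr).
\]
Since $u_t\ge0$, we have $\tau\le\varphi^+$. For $t>0$ we have $\Omega_t=\{\tau<t\}$. A vector $q$ is a \emph{supergradient} of $\tau$ at $x_0$ if $\tau(x)\le\tau(x_0)+q\cdot(x-x_0)+o(|x-x_0|)$. Let $\mathcal C$ be the set of points of $\{\tau>0\}$ at which $\tau$ has no nonzero supergradient. This section is devoted to the following result.

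\begin{prop}\label{sard}
The function $\tau$ is continuous, so that $\Gamma_t\subset\{\tau=t\}$. For almost every $t>0$,
\[
\HH^{n-1}(\{\tau=t\})<\infty\qquad\text{and}\qquad\HH^{n-1}(\mathcal C\cap\{\tau=t\})=0.
\]
If $\I$ is convex, $\varphi\in C^{3,1}(\R^n)$ and $n\ge2$, then $\HH^{n-2}(\mathcal C\cap\{\tau=t\})=0$ for almost every $t>0$.
\end{prop}

We need two lemmas. Set $R=2R_0+4$ and $E(t)=[v_t]_{0,R}$.

\begin{lem}\label{lip}
The function $E$ is Lipschitz and $E'>0$ almost everywhere. The function $E\circ\tau$ is Lipschitz in $\R^n$.
\end{lem}

\begin{proof}
Clearly $E$ is Lipschitz and nondecreasing. Let $A=\{E'=0\}$. Then $\partial_tu_t(x)=-1$ for almost every $(x,t)\in\R^n\times A$. As $u_t$ is nonnegative and nonincreasing in $t$, this gives $|A|\le u_0(x)$ for almost every $x$. Letting $|x|\to\infty$ we find $|A|=0$.

Let $|h|\le1$ and $\tau(x)<t<t'=\tau(x+h)$, so that $x\in B_{R/2}$. The function $Z=v_{t'}(\cdot+h)-v_t$ is negative at $x$. It satisfies $Z\ge v_{t'}-v_t-C|h|$, and hence
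\[
[Z^-]_{0,R}\le C|h|,\qquad [Z^+]_{0,R}\ge E(t')-E(t)-C|h|.
\]
Since $\{Z<0\}\subset\Omega_t$, \eqref{diff} and Lemma \ref{pos} force $E(t')-E(t)\le C|h|$. Now let $t\downarrow\tau(x)$.
\end{proof}

\begin{lem}\label{semi}
If $\I$ is convex and $\varphi\in C^{3,1}(\R^n)$, then $\tau$ is locally semiconcave in $\{\tau>0\}$.
\end{lem}

\begin{proof}
Given $t_\pm\ge0$ and $h\in\R^n$, let $t=\frac12(t_++t_-)$ and
\[
\bar u=\tfrac12\bigl(u_{t_+}(\cdot+h)+u_{t_-}(\cdot-h)\bigr),\qquad \bar v=\tfrac12\bigl(v_{t_+}(\cdot+h)+v_{t_-}(\cdot-h)\bigr).
\]
By (F3) we have $\I\bar u\le0$. Thus \eqref{least} gives $\bar u+C|h|^2\ge u_t$, and so $\bar v\ge v_t-C|h|^2$. The case $h=0$ shows that $E$ is convex. Being strictly increasing, it satisfies $E'\ge c(t_0)>0$ in $(t_0/2,\infty)$ for each $t_0>0$.

Now let $t_\pm=\tau(x\pm h)\ge t_0$, with $h$ small. Set $\eps=C_1|h|^2\le t_0/2$ and $Z=\bar v-v_{t-\eps}$. Then
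\[
[Z^-]_{0,R}\le C|h|^2,\qquad [Z^+]_{0,R}\ge c(t_0)\,\eps-C|h|^2.
\]
Up to a constant, $Z$ differs from $\bar u-u_{t-\eps}$ by $\delta\varphi(\cdot,h)$, whose $C^{1,1}$ norm is at most $C|h|^2$. By (F2), $M^-Z\le C|h|^2$ in $\Omega_{t-\eps}\supset\{Z<0\}$. If $C_1$ is large, Lemma \ref{pos} gives $Z(x)\ge0$. Since $\bar v(x)=0$, we get $v_{t-\eps}(x)=0$. This says that
\[
\tau(x)\ge\tfrac12\bigl(\tau(x+h)+\tau(x-h)\bigr)-C_1|h|^2.
\]
As $\tau$ is continuous by Lemma \ref{lip}, the result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sard}]
By the coarea formula, almost every level set of $E\circ\tau$ has finite $\HH^{n-1}$ measure, and $E\circ\tau$ is differentiable with nonzero gradient at $\HH^{n-1}$-almost all of its points. Since $E'>0$ almost everywhere, the exceptional levels correspond to a null set of values of $t$. If $E'(t)>0$, then $\tau$ itself is differentiable with nonzero gradient at those points. This proves the first part.

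Assume now that $\tau$ is locally semiconcave. Then every point of $\{\tau>0\}$ has a supergradient, so $0$ is a supergradient at each point of $\mathcal C$. Hence, locally,
\begin{equation}\label{quad}
|\tau(x)-\tau(y)|\le A|x-y|^2\qquad\text{for }x,y\in\mathcal C.
\end{equation}
Let $F\subset\mathcal C$ be a measurable set such that \eqref{quad} holds, with some constant $A$, for all $x,y\in F$ with $|x-y|\le r_0$. For $r\le r_0$, cover $F$ by cubes $Q_i$ of diameters $d_i\le r$ with $\sum d_i^n\le C(|F|+r)$. Each $\tau(F\cap Q_i)$ lies in an interval $T_i$ of length $Ad_i^2$, and
\[
\HH^{n-2}_r(F\cap\{\tau=t\})\le C\sum_i d_i^{n-2}\,1_{T_i}(t).
\]
Integrating in $t$ and using Fatou's lemma, we obtain
\begin{equation}\label{cover}
\int^*\HH^{n-2}(F\cap\{\tau=t\})\,dt\le CA|F|.
\end{equation}

By Alexandrov's theorem, the supergradient of $\tau$ is differentiable almost everywhere. Its derivative vanishes at almost every point of $\mathcal C$, since almost every point of $\mathcal C$ is a density point. So $\mathcal C=\mathcal C_0\cup\mathcal C_1$, where $|\mathcal C_0|=0$ and $\tau(y)-\tau(x)=o(|y-x|^2)$ for each $x\in\mathcal C_1$. For $F=\mathcal C_0$ the integral in \eqref{cover} vanishes. For any $A>0$, the set $\mathcal C_1$ is a countable disjoint union of sets to which \eqref{cover} applies with constant $A$. Summing and letting $A\downarrow0$, the integral vanishes for $F=\mathcal C_1$ too.
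\end{proof}

\section{Regularity of the free boundary at noncritical points}\label{sec4}

We call $t>0$ \emph{good} if $E'(t)$ exists and is positive, and $(x,t')\mapsto v_{t'}(x)$ is differentiable at $(x,t)$ for almost every $x$. Almost every $t$ is good. We fix one, and write $v=v_t$ and $w=\partial_tv_t$. Then $0\le w\le1$ and $[w]_{0,R}=E'(t)>0$.

\begin{prop}\label{reg}
Let $t$ be good, and let $q\ne0$ be a supergradient of $\tau$ at $x_0\in\Gamma_t$. Then $x_0\notin\Sing(u_t)$, and $-q\cdot\nabla v\ge\frac12|q|^2w$ almost everywhere near $x_0$.
\end{prop}

We first transfer Lemma \ref{pos} to derivatives.

\begin{lem}\label{inf}
Let $e\in S^{n-1}$, $\theta\in\R$ and $Z=\partial_ev+\theta w$. If $[Z^-]_{x_0,r}+K_0<c_0[Z^+]_{x_0,r}$, then
\[
v_{t-h\theta}(\cdot-he)\le v_t\quad\text{in }B_{r/2}(x_0)
\]
for all small $h>0$. In particular, $Z\ge0$ almost everywhere in $B_{r/2}(x_0)$.
\end{lem}

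\begin{proof}
The quotients $Z_h=(v_t-v_{t-h\theta}(\cdot-he))/h$ are uniformly bounded and converge to $Z$ almost everywhere. By \eqref{diff}, $M^-Z_h\le K_0$ in $\{Z_h<0\}$. So Lemma \ref{pos} applies to $Z_h$ when $h$ is small.
\end{proof}

Taking $\theta$ large in the lemma, we find
\begin{equation}\label{start}
|\nabla v|\le C_t\,w\quad\text{a.e. in }B_{R/2}.
\end{equation}
Applying \eqref{wH} to $w_h=(v_{t+h}-v_t)/h$ and letting $h\downarrow0$, we also have
\begin{equation}\label{wlow}
w\ge c\,r^{2s}[w]_{z,r}>0\quad\text{a.e. in }B_{r/2}(z),\qquad\text{whenever }B_r(z)\subset\Omega_t.
\end{equation}

\begin{lem}\label{osc}
Let $x_0\in\Gamma_t$ and $r_0\le1$. Assume that $\Omega_t\cap B_r(x_0)$ contains a ball of radius $r/4$ for every $r\le r_0$. Then $[w]_{x_0,r}\to\infty$ as $r\downarrow0$, and there is $p(x_0)\in\R^n$ such that
\[
|\nabla v-p(x_0)\,w|\le C|x-x_0|^\alpha\,w\quad\text{a.e. in }B_{r_0}(x_0).
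\]
Here $\alpha>0$ depends only on $n,s,\lambda,\Lambda$. The constant $C$ depends also on $\varphi$, $t$ and $r_0$, but not on $x_0$.
\end{lem}

\begin{proof}
All balls without a center are centered at $x_0$. Let $r_k=2^{-k}r_0$, write $[\,\cdot\,]_k=[\,\cdot\,]_{x_0,r_k}$, and let $A_k=[w]_k$. By \eqref{wlow},
\[
A_{k+1}-A_k\ge c\,r_k^{-n-2s}\int_{B_{r_k}}w\ge cA_k.
\]
So $A_{k+1}\ge2^\gamma A_k$, with $\gamma=\gamma(n,s,\lambda,\Lambda)>0$.

Fix $e\in S^{n-1}$. It suffices to construct $m_k$ nondecreasing and $M_k$ nonincreasing such that
\[
m_kw\le\partial_ev\le M_kw\quad\text{a.e. in }B_{r_k},\qquad M_k-m_k=\omega_k:=2^{-\alpha k}\omega_0.
\]
By \eqref{start} we can take $M_0=-m_0=\omega_0/2$ for any large $\omega_0$. Suppose the sequences are defined up to $k$, and let
\[
Z_1=\partial_ev-m_kw,\qquad Z_2=M_kw-\partial_ev.
\]
For $j<k$ we have $Z_i^-\le(\omega_j-\omega_k)w$ in $B_{r_j}\setminus B_{r_{j+1}}$. Outside $B_{r_0}$ we have $Z_i^-\le C+(\omega_0-\omega_k)w$. Therefore
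\[
[Z_i^-]_k\le Cr_0^{-2s}+C\sum_{j<k}(\omega_j-\omega_k)A_j\le Cr_0^{-2s}+C\omega_kA_k\sum_{l\ge1}(2^{\alpha l}-1)2^{-\gamma l}.
\]
We choose $\alpha<\gamma$ small and then $\omega_0$ large. Since $\omega_kA_k\ge\omega_0A_0$, we obtain $[Z_i^-]_k+K_0\le c_0\omega_kA_k/8$.

As $Z_1+Z_2=\omega_kw$, one of the two functions has $[Z_i^+]_k\ge\omega_kA_k/2$. Lemma \ref{inf} then applies to $Z_i-c_0\omega_kw/8$, which is thus nonnegative in $B_{r_{k+1}}$. If $1-2^{-\alpha}\le c_0/8$, this allows us to define $m_{k+1}$ and $M_{k+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
For small $r$, the ball of radius $r/4$ centered at $x_0-rq/(2|q|)$ lies in $\{\tau<t\}=\Omega_t$. So Lemma \ref{osc} applies at $x_0$. Let $p=p(x_0)$.

\emph{Step 1.} We show that $p=-q$. Let $e\in S^{n-1}$ and $\theta>-p\cdot e$. Then $Z=\partial_ev+\theta w$ satisfies $Z\ge cw$ near $x_0$. Hence $[Z^-]_{x_0,r}$ stays bounded and $[Z^+]_{x_0,r}\to\infty$ as $r\downarrow0$. By Lemma \ref{inf}, $v_{t-h\theta}(x_0-he)=0$ for small $h$, that is,
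\[
\tau(x_0-he)\ge t-h\theta.
\]
This gives $q\cdot e\le\theta$. Therefore $(p+q)\cdot e\le0$ for all $e$, and $p=-q$. The last assertion of the proposition follows.

\emph{Step 2.} Since $p\neq0$, in a neighborhood of $x_0$ we have $\partial_ev\ge0$ for all unit vectors $e$ with $e\cdot p\ge|p|/2$. So $\Omega_t$ is a Lipschitz epigraph near $x_0$, with interior cones of half-angle $\pi/3$. Lemma \ref{osc} now applies at all $x\in\Gamma_t$ near $x_0$, with uniform constants.

As $w>0$ almost everywhere in $\Omega_t$, comparing the estimates at two such points gives $|p(x)-p(x')|\le C|x-x'|^\alpha$. Moreover $\partial_ev\ge0$ in $B_r(x)$ whenever $e\cdot p(x)\ge Cr^\alpha$. Hence $\Gamma_t$ is differentiable at $x$ with normal $p(x)/|p(x)|$, and it is $C^{1,\alpha}$ near $x_0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th3}]
For good $t$, Proposition \ref{reg} gives $\Sing(u_t)\subset\mathcal C\cap\{\tau=t\}$. So Theorem \ref{th3} follows from Proposition \ref{sard}.

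For Theorem \ref{th1} it remains to check that each $x_0\in\Gamma_t\setminus\mathcal C$ is regular. Let $q\ne0$ be a supergradient at $x_0$, and $e=-q/|q|$. By semiconcavity, $\Omega_t$ contains a ball $B$ with $x_0\in\partial B$ and inner normal $e$ at $x_0$. Let $d_B=\dist(\cdot,B^c)$, and let $\xi$ solve $L\xi=-1$ in $B$ and $\xi=0$ outside $B$. By \cite[Theorem 1.1]{RW}, $\xi$ is continuous and $\xi\ge c\,d_B^s$.

Adding to $\xi$ a large bump supported in the concentric ball $\frac12B$, we get a subsolution of $L$ in $B\setminus\overline{\frac12B}$. By \eqref{wH}, $w_h\ge c$ in $\frac12B$ for all small $h$. By comparison $w_h\ge c\,d_B^s$, and so $w\ge c\,d_B^s$. Proposition \ref{reg} now gives $\partial_ev\ge c\,d_B^s$ near $x_0$. Hence $v(x_0+re)\ge cr^{1+s}$ for small $r$.
\end{proof}

\section{Self-similar operators}\label{sec5}

We describe here the setting common to both examples. From now on $n\ge3$ and $v=u-\varphi$. We fix a radial $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ in $B_1$.

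Let $S\ge1000$ and $\rho,\kappa\in(0,\frac12)$. Let $Y$ be a finite set, possibly empty, with $0\notin Y$. For $y\in Y\cup\{0\}$, let $k_y\ge0$ be an even bounded function supported in $B_{2S}$, with $\inf_{B_S}k_y>0$. We assume that all the $k_y$ have the same second moments. Define
\begin{gather*}
L_{j,y}U(x)=\rho^{-2sj}\int\bigl(U(x+\rho^jz)-U(x)\bigr)k_y(z)\,dz,\\
N_jU=\max\Bigl\{L_{j,0}U,\ \max_{y\in Y}L_{j,y}U-\rho^{2j}\Bigr\}.
\end{gather*}
Let $L_\infty$ be the operator with kernel $K_\infty(z)=c(1-\chi(2z/S))|z|^{-n-2s}$, where $c$ is chosen so that $\int K_\infty=\kappa$. We set
\[
J=\sum_{j\ge0}N_j,\qquad J'=\sum_{j\ge1}N_j,\qquad \I=J+L_\infty,\qquad \I_0=\sum_{j\ge0}L_{j,0}+L_\infty.
\]
The kernels $\sum_j\rho^{-(n+2s)j}k_{y_j}(z/\rho^j)+K_\infty(z)$ are comparable to $|z|^{-n-2s}$, uniformly in the sequence $(y_j)$. Thus $\I$ is a convex operator of the form \eqref{I}. If $Y=\emptyset$, it equals the linear operator $\I_0$.

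Put $N_j^\varphi V=N_j(V+\varphi)-L_{j,0}\varphi$, and define $J^\varphi$ and $J'^\varphi$ by summing in $j$. If $Y=\emptyset$ these operators do not depend on $\varphi$. In general, since the second moments agree,
\begin{equation}\label{mom}
|(L_{j,y}-L_{j,0})\varphi|\le C\rho^{(4-2s)j}\|D^4\varphi\|_\infty.
\end{equation}
So $J^\varphi V$ and $J'^\varphi V$ differ from $JV$ and $J'V$ by at most $C\|D^4\varphi\|_\infty$.

The equation that will be reproduced at all scales is
\begin{equation}\label{P}
\min\bigl(h+\kappa V-J^\varphi V,\ V\bigr)=0.
\end{equation}
If $\tilde V(x)=\rho^{-2-2s}V(x'+\rho x)$ and $\tilde\varphi$ is defined likewise, then
\begin{equation}\label{scale}
(J'^\varphi V)(x'+\rho x)=\rho^2(J^{\tilde\varphi}\tilde V)(x).
\end{equation}
The first lemma provides the initial scale.

\begin{lem}\label{base}
Let $h_0\ge-2$ be smooth and equal to $|x|^2-1$ outside a compact set. If $Y\ne\emptyset$, assume that $h_0=|x|^2-1$ everywhere. Suppose that some nonnegative $\psi\in C_c^\infty(B_{S/8})$ satisfies $\I\psi\le h_0-c$ in $\R^n$, with $c>0$.

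Then, for each $\delta>0$, there is an open ball $\mathcal U\subset C^4(\R^n)$ with smooth center such that every $\varphi\in\mathcal U$ has the following properties. It satisfies \eqref{hyp}. The function $V=v1_{B_{3S}}$ satisfies $V\le\psi$, and solves \eqref{P} in $B_{S/4}$ with $\|h-h_0\|_{C^2(B_{S/4})}\le\delta$. If $Y\neq\emptyset$, then also $\|D^4\varphi\|_\infty\le\delta$.
\end{lem}

\begin{proof}
The symbol of $-\I_0$ is comparable to $|\xi|^{2s}$. So, for $f\in C_c^\infty$, the Fourier transform gives a smooth solution of $-\I_0U=f(\cdot/R)$ which tends to zero at infinity and satisfies $\|D^kU\|_\infty\le C_{f,k}R^{2s-k}$. For $R$ large, define in this way $U_0$ and $U_1$ by
\[
-\I_0U_0=h_0\,\chi(x/R),\qquad -\I_0U_1=h_0\,\chi(x/R)+2\chi(x/\sqrt R)\ge0.
\]
Then $U_1>0$ and $0\le U_1-U_0\le CR^s$. If $Y\ne\emptyset$, we have $\|D^4U_i\|_\infty\to0$ as $R\to\infty$. In either case, by \eqref{mom}, $\I$ and $\I_0$ agree on $U_1$ and on $2U_1$.

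Let $\zeta=(\|U_0\|_\infty+2)(1-\chi(x/2R))$, and let $\mathcal U$ be the ball with center $U_0-\zeta$ and radius $\delta'$. We take $\delta'\le1/R$ and $\delta'\le\inf_{B_{4R}}U_1$. If $Y\ne\emptyset$, then $\|D^4\zeta\|_\infty\le CR^{2s-2}$, so $D^4\varphi$ is small for $\varphi\in\mathcal U$.

For $\varphi\in\mathcal U$ we have $\{\varphi>0\}\subset B_{4R}$, and $2U_1$ is a decaying supersolution above $\varphi$. So the solution $u$ exists, and $u\le U_1+\delta'$ by \eqref{least}. We also have $u\ge U_0-\delta'$. Indeed, at a negative minimum of $u-U_0+\delta'$ we would have $\zeta>0$, hence $\I_0U_0=0$, and so $0\ge\I u\ge\I_0(u-U_0)>0$.

Write $u=Z+g$, with $Z=v-\zeta$ and $g=\varphi+\zeta$. We have shown that $|Z|\le C_1R^s$. In $B_{2R}$ we have $Z=v$ and $g=\varphi$. By \eqref{mom},
\[
\I Z\ge h_0-o(1)\quad\text{in }\{Z>0\}\cap B_R,\qquad\text{as }R\to\infty.
\]
The function $\bar\psi=\psi+C_1R^s(1-\chi(2x/R))$ lies above $Z$ outside $B_R$, and $\I\bar\psi\le h_0-c+CR^{-s}$. So $Z-\bar\psi$ has no positive maximum, and $v\le\psi$ in $B_{R/2}$.

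It follows that in $B_{S/4}$ we have $\I u=J^\varphi V-\kappa V-h$, where
\[
h(x)=-\I_0g(x)-\int_{|z|\ge R/2}Z(z)K_\infty(x-z)\,dz.
\]
Finally, $\|h-h_0\|_{C^2(B_{S/4})}\le C\delta'+CR^{-s}$, and we take $R$ large.
\end{proof}

The second lemma turns a tree of wells into a set of wild points.

\begin{lem}\label{tree}
Let $P\ge2$ be an integer and $M\le1/(4\rho)$. Suppose we are given a rooted tree of points in $\R^n$ such that each point $x$ of generation $j$ has the following properties.
\begin{itemize}
\item[(a)] It lies in a component of $\{v>0\}$ contained in $B_{2\rho^j}(x)$.
\item[(b)] It has $P$ children, which lie in $B_{M\rho^j}(x)$ at mutual distances at least $5M\rho^{j+1}$.
\item[(c)] For each child $x'$ we have $v\le C\rho^{2j}$ in $B_{\rho^j}(x')$.
\end{itemize}
Then the set of wild points has dimension at least $\log P/\log(1/\rho)$.
\end{lem}

\begin{proof}
Each branch $(x_j)$ converges to a point $x_\infty$, with $|x_\infty-x_j|\le2M\rho^j$. The components in (a) shrink to $x_\infty$, and (c) gives $v\le C\rho^{2j}$ in $B_{\rho^j/2}(x_\infty)$. So $x_\infty$ is wild. Two branches that split at generation $j+1$ have limits at distance at least $M\rho^{j+1}$. The bound on the dimension follows from the mass distribution principle.
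\end{proof}

\section{Persistent singularities: Convex operators}\label{sec6}

In this section we prove Theorem \ref{th4}. The kernels are chosen so that a well at the origin subtracts from the paraboloid $|x|^2$ the maximum of about $\rho^{-n}$ of its tangent planes. Constants depend only on $n$ and $s$, and $\rho$ is small. We set $\eps=\rho^3$ and $\eta=\rho^6$.

\subsection{The operator}

Let $z_0=100e_1$, $D=B_{10}(z_0)$, and $m_0=\int(1-|x|^2)_+\,dx$. Let $m$ be a parameter in the interval $\mathcal M=\{|m/m_0-1|\le10^{-6}\}$. Put
\[
Y=10S\rho\,\mathbb Z^n\cap B_1(z_0),\qquad q_y(z)=\frac{2y\cdot z-|y|^2+\rho^2+\eps t_y}{m}.
\]
The numbers $t_y\in[-K,K]$ and the constant $K$ are chosen later. Until then we use only that $\eps|t_y|\le\rho^2$. Notice that $q_y>0$ in $B_{16}(z_0)$.

Fix a constant $\Theta$ with $2\int_Dq_y\le\Theta-1$ for all $y$, and then $S_1\ge1000$ with $S_1^2\ge8\Theta+16$. For $S\ge4S_1$ and $A=B_S\setminus B_{S/2}$, define
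\begin{align*}
k_0&=\eps\,1_{B_S}/|B_S|+(1-\eps)1_A/|A|,\\
k_y(z)&=k_0(z)+(q_y1_D)(z)+(q_y1_D)(-z)+a_y1_{B_{2S_1}\setminus B_{S_1}}(z)+r_y(z).
\end{align*}
Here $a_y\ge0$ is chosen so that the terms before $r_y$ have total mass $\Theta$. The function $r_y$ is $1_A$ times the even quadratic polynomial for which $\int r_y=0$ and $k_y$ has the same second moments as $k_0$. By scaling, $|r_y|\le CS^{-n-2}$. We fix $S$ so large that $k_y\ge k_0/2$. Finally, we define $\kappa$ by
\begin{equation}\label{kappa}
\kappa=\rho^{2s}(\Theta+\kappa).
\end{equation}

Suppose that $U$ vanishes outside $B_{120}$, and let $c_U=\eps|B_S|^{-1}\int U$. Then in $B_{S_1/2}$ we have $L_\infty U=-\kappa U$ and
\begin{equation}\label{L0}
L_{0,0}U=c_U-U,\qquad L_{0,y}U=c_U-\Theta U+\int_Dq_y(z)\bigl(U(\cdot-z)+U(\cdot+z)\bigr)dz.
\end{equation}

\subsection{A model solution}

Fix $\sigma\in(0,\frac1{10})$ and an even $\psi_0\in C_c^\infty(B_2)$ with $(1+2\sigma-|x|^2)_+\le\psi_0\le2$, in such a way that both $\int\psi_0$ and $\int(1-\sigma-|x|^2)_+$ belong to $\mathcal M$. Let $\psi_1$ be smooth and supported in the two balls $B_{13}(\pm z_0)$, with $0\le\psi_1\le1$ and $\psi_1=1$ in $B_{12}(\pm z_0)$. Set $\psi=\psi_0+\psi_1/(2\Theta)$.

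\begin{lem}\label{barrier}
Both $J\psi$ and $\I\psi$ are at most $|x|^2-1-\sigma$ in $\R^n$.
\end{lem}

\begin{proof}
We have $|J'\psi|\le C\rho^{2-2s}$. If $|x|\ge S_1/2$, then $N_0\psi\le2\Theta\le|x|^2-4$ and $L_\infty\psi\le1$.

If $|x|<S_1/2$, then $L_\infty\psi\le0$ and we use \eqref{L0}. First, $L_{0,0}\psi\le|x|^2-1-2\sigma+C\eps$. Outside $B_{12}(\pm z_0)$ the integral in \eqref{L0} sees only $\psi_1$ and is at most $1/2$, so $L_{0,y}\psi-1\le L_{0,0}\psi$. In $B_{12}(z_0)$ it sees only $\psi_0$, and it is at most
\[
\int q_y(x-z)\psi_0(z)\,dz=q_y(x)\int\psi_0\le(1+3\cdot10^{-6})(|x|^2+2\rho^2)\le|x|^2+\tfrac1{20}.
\]
Since $\Theta\psi=1/2$ there, we get $L_{0,y}\psi-1\le|x|^2-1.4$. The ball $B_{12}(-z_0)$ is treated in the same way.
\end{proof}

We will use the following comparison principle. Let $V_1,V_2\ge0$ be bounded, with $V_1=0$ outside $B_{120}$, and let $a\ge0$. Then
\begin{equation}\label{comp}
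\I V_1\ge f-a\ \text{ in }\{V_1>0\},\quad \I V_2\le f\ \text{ in }B_{200}\quad\Longrightarrow\quad V_1\le V_2+4a.
\end{equation}
Indeed, suppose that $V_1-V_2$ has a positive maximum at $x$. Then $V_1-V_2\le0$ in $x+A$, and each linear operator in $\I$ gives mass at least $1/4$ to $A$. So (F2) yields $-a\le-\frac14(V_1-V_2)(x)$.

\begin{lem}\label{model}
For any choice of the $t_y$ there is $m\in\mathcal M$ such that the problem
\[
\min(|x|^2-1-\I V_*,\ V_*)=0\quad\text{in }\R^n
\]
has an even continuous solution with $(1-\sigma-|x|^2)_+\le V_*\le\psi$ and $\int_{B_2}V_*=m$.
\end{lem}

\begin{proof}
For each $m\in\mathcal M$, Perron's method gives a solution $V^m$ with $0\le V^m\le\psi$. By \eqref{comp} it is continuous and unique, hence even. If $V^m-(1-\sigma-|x|^2)$ had a negative minimum at $x$, we would have $|x|<1$ and
\[
|x|^2-1\ge\I V^m(x)\ge-(1+\kappa)V^m(x)-C\rho^{2-2s}\ge|x|^2-1+\sigma-\kappa-C\rho^{2-2s}.
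\]
This is false for small $\rho$. Thus $m\mapsto\int_{B_2}V^m$ maps $\mathcal M$ into itself.

It remains to see that this map is continuous. Let $V^m_r$ be a mollification of $V^m$ at scale $r<1$. The kernels are Lipschitz functions of $m$. So, by (F3), $V^m_r$ is a supersolution for the parameter $m'$, with right hand side $|x|^2-1+r^2+C_r|m-m'|$. By \eqref{comp},
\[
V^{m'}\le V^m_r+4r^2+4C_r|m-m'|.
\]
Integrating over $B_3$, and exchanging $m$ and $m'$, we obtain the continuity. Hence the map has a fixed point.
\end{proof}

\subsection{Reproduction of wells}

We take $m$ and $V_*$ from Lemma \ref{model}. Assume that $\|D^4\varphi\|_\infty\le\delta$, where $\delta$ is much smaller than $\eta$. Given a point $x_j$, let
\[
V(x)=\rho^{-(2+2s)j}v(x_j+\rho^jx)1_{B_{200}}(x),\qquad \varphi_j(x)=\rho^{-(2+2s)j}\varphi(x_j+\rho^jx).
\]
Then $\|D^4\varphi_j\|_\infty\le\delta\rho^{(2-2s)j}$. We say that $x_j$ is a \emph{well of generation $j$} if $V$ vanishes outside $B_{120}$ and solves \eqref{P} in $B_{200}$, with obstacle $\varphi_j$ and with a function $h\in C^2(B_{200})$ such that
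\[
\nabla h(0)=0,\qquad|h(0)+1|\le\eps,\qquad|D^2h-2\Id|\le\eta\,\bigl(2-\rho^{(2-2s)j}\bigr).
\]

\begin{prop}\label{step1}
The constant $K$ can be fixed so that the following holds for small $\rho$. Let $x_j$ be a well of generation $j$. Then $V\le\psi$ and $V(0)>0$. Moreover, there is a polynomial $Q$ of degree at most two, with $|Q|\le K-1$ in $B_1(z_0)$, such that each $y\in Y$ with $|t_y-Q(y)|\le\rho^2/2$ gives a well of generation $j+1$ at a point $x_j+\rho^j(y+O(\eps))$.
\end{prop}

\begin{proof}
\emph{Step 1.} We compute the right hand side near $z_0$. We have $\I V\le|x|^2-1+2\eps$ in $B_{200}$, and $\I V\ge|x|^2-1-2\eps$ in $\{V>0\}$. By \eqref{comp} and Lemma \ref{barrier},
\[
V\le\psi\qquad\text{and}\qquad|V-V_*|\le8\eps.
\]
In particular $V(0)>0$. Set $\mu=\frac1m\int_{B_2}V$ and $\xi=\frac1m\int_{B_2}zV(z)\,dz$. By Lemma \ref{model}, $|\mu-1|+|\xi|\le C\eps$.

For $U=V$ and $x\in B_{14}(z_0)$, the integral in \eqref{L0} is at most
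\[
P_y(x)=\int_{B_2}q_y(x-z)V(z)\,dz=\mu\,(2y\cdot x-|y|^2+\rho^2+\eps t_y)-2y\cdot\xi,
\]
with equality in $B_8(z_0)$. Define
\[
H_y=h-c_V+1-P_y-(L_{0,y}-L_{0,0})\varphi_j.
\]
The function $U=V1_{B_{14}(z_0)}$ solves $\min(f-J'^{\varphi_j}U,\,U)=0$ in $B_{14}(z_0)$, where
\begin{equation}\label{f}
f=h+\kappa V-N_0^{\varphi_j}V\ \ge\ \min\Bigl\{h-c_V+(1+\kappa)U,\ \min_{y\in Y}H_y+(\Theta+\kappa)U\Bigr\}.
\end{equation}
Equality holds in $B_8(z_0)$. The first entry of the minimum is larger than $1$. Completing the square, we find
\begin{equation}\label{H}
H_y(x)=|x-\mu y|^2-\rho^2+\eps\bigl(Q(y)-t_y\bigr)+O(K\eps^2),
\end{equation}
where
\[
\eps\,Q(y)=\mu(1-\mu)|y|^2+2y\cdot\xi+1+h(0)-c_V-(\mu-1)\rho^2.
\]
In $B_1(z_0)$ the polynomial $Q$ is bounded by a constant that does not depend on $K$. We fix $K$ so that this constant is at most $K-1$.

\emph{Step 2.} We show that $U$ splits into isolated pieces. Let $d=\dist(\cdot,\mu Y)$ and
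\[
\Psi(x)=\rho^{2+2s}\sum_{y\in Y}\psi\Bigl(\frac{x-\mu y}\rho\Bigr).
\]
The points $\mu y$ are $9S\rho$ apart, and $J'$ has range $S\rho$. So $J'\Psi(x)$ involves only the term whose center is nearest to $x$. By \eqref{scale} and Lemma \ref{barrier},
\[
J'\Psi\le\min\{C\rho^2,\ d^2-(1+\sigma)\rho^2\}.
\]
On the other hand, $f\ge\min\{1,\,d^2-\rho^2-C\eps\}$ by \eqref{f} and \eqref{H}. Hence $U-\Psi$ has no positive maximum, and $U\le\Psi$.

\emph{Step 3.} Let $|t_y-Q(y)|\le\rho^2/2$. By \eqref{H}, $H_y$ attains its minimum at a point $x'=\mu y+O(\eps)$. In $B_{200\rho}(x')$ we have $f=H_y+(\Theta+\kappa)U$. By \eqref{scale}, \eqref{kappa} and Step 2, the function $\rho^{-2-2s}U(x'+\rho x)1_{B_{200}}(x)$ vanishes outside $B_{120}$ and solves \eqref{P} in $B_{200}$, with
\[
\tilde h(x)=\rho^{-2}H_y(x'+\rho x).
\]
We have $\nabla\tilde h(0)=0$ and $|\tilde h(0)+1|\le\eps/2+C\rho^4\le\eps$. Since $P_y$ is affine, $D^2H_y$ differs from $D^2h$ by at most $C\delta\rho^{(2-2s)j}$. This gives the required bound on $D^2\tilde h$.
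\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Choose the $t_y$ independently and uniformly in $[-K,K]$. The polynomials of degree at most two with $|Q|\le K-1$ in $B_1(z_0)$ have a $\rho^2/4$-net, in the supremum norm on that ball, with at most $\rho^{-C}$ elements. For each $Q$ in the net, the number of $y$ with $|t_y-Q(y)|\le\rho^2/4$ is binomial, with mean
\[
\frac{\rho^2}{4K}\,\#Y\ge2c\rho^{2-n}.
\]
By Chernoff's bound, it is below $c\rho^{2-n}$ with probability at most $\exp(-c\rho^{2-n}/4)$. Since $n\ge3$, for small $\rho$ there is a choice of $(t_y)$ for which this happens for no element of the net. We fix this choice, and then fix $m$ by Lemma \ref{model}. The operator is now defined.

By Proposition \ref{step1}, every well produces at least $c\rho^{2-n}$ wells of the next generation. Apply Lemma \ref{base} with $h_0=|x|^2-1$ and $\delta$ small. For each $\varphi\in\mathcal U$, the minimum point of $h$ is a well of generation zero. So Lemma \ref{tree} applies with $M=102$ and $P\ge c\rho^{2-n}$. The resulting lower bound on the dimension tends to $n-2$ as $\rho\downarrow0$.
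\end{proof}

\section{Persistent singularities: Linear operators}\label{sec7}

We now prove Theorem \ref{th2}. A linear operator cannot take a maximum of planes, so we take the corners from the solution itself. In a well, $V$ is close to $(1-|x|^2)_+$, and two externally tangent translates of this function add up to approximately $2|x_i|$. Corners of this kind will split a second, very shallow well into many cells. The object that is reproduced is therefore a pair formed by a deep well and a shallow one.

Let $\vartheta=(1-3s)/30$, so that $n\vartheta\ge3$ and $n>90$. For a large integer $N$, set
\begin{gather*}
\rho=N^{-1/\vartheta},\qquad \ell=\rho^{2/3},\qquad\ell'=\ell/N^2,\qquad\eps=\rho^3,\qquad\eta=\rho^8,\\
\kappa=\rho^{2s},\qquad z_0=(\ell/\rho)e_1,\qquad S=10|z_0|.
\end{gather*}
Then
\begin{equation}\label{par}
\ell\le N^{-20},\qquad \rho^{-2s}\ell=\rho^{2-2s}\ell^{-2}=N^{-20}.
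\end{equation}
Constants depend only on $n$ and $s$, and $o(\cdot)$ refers to $N\to\infty$. We call a quantity \emph{negligible} if it is $O(e^{-cN})$. Such a quantity is smaller than every power of $\rho$.

\subsection{The pattern}

A \emph{wall} is a hyperplane $\{x_i=\gamma\}$. We use the following $N_1=1+2N(n-1)$ walls:
\[
\{x_1=\gamma_1\},\qquad\bigl\{x_i=\pm\bigl((l-\tfrac12)\ell+d_i\bigr)\bigr\}\quad(2\le i\le n,\ 1\le l\le N).
\]
Here
\[
a=\frac{\ell}{2-\ell N_1},\qquad T=1+aN_1,\qquad\gamma_1=\frac{\rho^2}{\ell(2-\ell)},\qquad d_i=\frac{2\eps N^{1-i}}{T\ell}.
\]
Notice that $2a=T\ell$. A sum $\sum$ without an index runs over all walls. To each wall we attach the two points $p^\pm=(\pm1-\gamma)e_i$, which satisfy
\begin{equation}\label{caps}
1-|x+p^\pm|^2=\mp2(x_i-\gamma)-|x-\gamma e_i|^2.
\end{equation}
We say that the sign $+$ is \emph{active} at $x$ if $x_i<\gamma$, and that $-$ is active if $x_i>\gamma$. Let
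\[
F(x)=|x|^2-a\sum\bigl(2|x_i-\gamma|-|x-\gamma e_i|^2\bigr).
\]
On each cell cut out by the walls we have $F=T|x-c|^2+F(c)$, where $c$ is one of the \emph{centers}
\[
c_\nu^\pm=\bigl(\ell(\gamma_1\pm1)/2,\ \ell\nu\bigr),\qquad\nu=(\nu_2,\dots,\nu_n)\in\{-N,\dots,N\}^{n-1}.
\]
Continuity across a wall gives $F(c+\ell e_i)-F(c)=2T\ell(\gamma-c_i-\ell/2)$. So, with $F_0=F(c_0^+)=O(N^2\ell^2)$,
\begin{equation}\label{values}
F(c_\nu^+)=F_0+\theta(\nu),\quad F(c_\nu^-)=F(c_\nu^+)-T\rho^2,\quad\theta(\nu)=4\eps\sum_{i=2}^n|\nu_i|N^{1-i}.
\end{equation}
By expansion in base $N$, every multiple of $4\eps N^{1-n}$ in $[0,4\eps)$ is a value of $\theta$.

\subsection{The operator}

Let $w\in[\frac12,1]$ and $\beta\in\overline{B_{\ell'}}$ be parameters. For the wall $\{x_1=\gamma_1\}$ set $r=a/w$ and $\zeta^\pm=p^\pm\mp\beta$. For the other walls set $r=a$ and $\zeta^\pm=p^\pm$. Let $\omega$ be the standard radial mollifier at scale $\ell'$. Fix a nonnegative $\chi_1\in C_c^\infty(B_7)$ equal to $100-|z|^2$ in $B_5$. Define
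\begin{gather*}
g(z)=\sum r\bigl(\omega(z+z_0-\zeta^+)+\omega(z+z_0-\zeta^-)\bigr)+\eta\chi_1(z+z_0),\\
\tilde k(z)=g(z)+g(-z),\qquad k(z)=\tilde k(z)+e^{-N}\chi(z/S)+\hat k(z).
\end{gather*}
Here $\hat k\ge0$ is a multiple of a fixed smooth radial function supported in $B_{20}\setminus B_{10}$, chosen so that $\int k=1-\kappa$. This is possible because $\int\tilde k\le CN\ell$.

We take $Y=\emptyset$ and $k_0=k$ in Section \ref{sec5}. The operator $L=\I$ is linear, its kernel satisfies the bounds in Theorem \ref{th2}, and
\[
JV-\kappa V=J'V+k*V-V.
\]
The operator $J'$ has range $20\ell$. By \eqref{par}, the second moment of its kernel is at most $C\ell^2N^{-19}$.

To fix $w$ and $\beta$, let $X_t$ be the symmetric L\'evy process with generator $J'$ and $X_0=0$. We call \emph{long} the jumps that come from the term $\tilde k$ in $L_{1,0}$. They equal $\pm\ell e_1+O(\rho)$, and their total rate is at most $CN^{-19}$. Let $Z_t$ be their signed count, and let $\sigma_\pm$ be the first time that $Z_t=\pm1$. Put
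\[
\bar w=\E\int_0^{\sigma_+}e^{-t}\,dt,\qquad\bar\beta=\frac1{\bar w}\,\E\int_0^{\sigma_+}e^{-t}X_t\,dt.
\]
Then $1-CN^{-19}\le\bar w\le1$. Since $\E|X_t|^2\le Ct\ell^2N^{-19}$, we also have $|\bar\beta|\le\ell'$. Given the path of $Z$, the mean of $X_t$ is $Z_t$ times the mean of a positive long jump. So $(\bar w,\bar\beta)$ depends continuously on $(w,\beta)$. By Brouwer's theorem we can fix the parameters so that $(\bar w,\bar\beta)=(w,\beta)$. The operator is now defined.

Let $\sigma_0$ be the first time at which $t=N$, or $N$ long jumps have occurred, or $|X_t-\ell Z_te_1|\ge\ell/100$. We claim that $\mathbb P(\sigma_0<N)$ is negligible. It is negligibly likely that $N$ long jumps occur before time $N$, or that the term $e^{-N}\chi$ in $L_{1,0}$ produces a jump before that time. The remaining jumps of $X_t-\ell Z_te_1$ are symmetric, have size $O(\rho)$, and have second moment at most $C\ell^2N^{-19}$ per unit time. The claim follows from the exponential martingale inequality with parameter $N/\ell$.

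For each wall and sign we define a stopping time $\sigma$. It is $\min(\sigma_0,\sigma_\pm)$ for the wall $\{x_1=\gamma_1\}$, and $\sigma_0$ for the others. By the choice of $w$ and $\beta$, the measure
\begin{equation}\label{occ}
f\ \longmapsto\ r\,\E\int_0^\sigma e^{-t}\,(\omega*f)(\zeta^\pm-p^\pm+X_t)\,dt
\end{equation}
has mass $a$ and barycenter $0$, up to negligible errors. Let $\pi^\pm$ be this measure divided by its mass. The two measures $\pi^\pm$ of a wall are reflections of each other. Thus they have the same second moment, which is at most $\ell^2$. We define $b_0$ and $b_*$ by
\begin{equation}\label{bstar}
b_0=F_0+a\sum\int|z|^2\,d\pi^+(z),\qquad Tb_*-b_0-2\eps=T\rho^2b_*.
\end{equation}
Then $b_*=F_0+o(\ell^2)=O(N^2\ell^2)$.

We will also need a barrier. Fix $\psi_0\in C_c^\infty(B_{1.9})$ with $0\le\psi_0\le2$ and $\psi_0=2$ in $B_{1.8}$. Let $\mathcal Z$ be a finite set of points at mutual distances at least $10$, and let $\Psi_{\mathcal Z}=\sum_{z\in\mathcal Z}\psi_0(\cdot-z)$. Then
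\begin{equation}\label{bar2}
J\Psi_{\mathcal Z}-\kappa\Psi_{\mathcal Z}\le\tfrac12\dist(\cdot,\mathcal Z)^2-\tfrac32.
\end{equation}
Indeed, the left hand side is $\hat k*\Psi_{\mathcal Z}-\Psi_{\mathcal Z}+o(1)$. The term $\hat k*\Psi_{\mathcal Z}$ is at most $2$, and it vanishes within distance $8$ of $\mathcal Z$.

\subsection{Reproduction of wells}

Let $G=B_3\cup B_3(z_0)$. We say that $x_j$ is a \emph{well of generation $j$} if, for some $A\in[1,2^j]$, the function
\[
V(x)=A^{-1}\rho^{-(2+2s)j}v(x_j+\rho^jx)1_G(x)
\]
vanishes outside $B_2\cup B_2(z_0)$ and solves \eqref{P} in $G$, with a function $h\in C^2(G)$ of the following kind:
\begin{itemize}
\item[(W1)] $|D^2h-2\Id|\le\eta$ in $G$;
\item[(W2)] $\nabla h(0)=\nabla h(z_0+\xi)=0$ for some $\xi$ with $|\xi|\le\rho^6$;
\item[(W3)] the depths $b_1=-h(0)$ and $b=-h(z_0+\xi)$ satisfy $|b-b_*|\le\eps$ and $|b_1-b-1|\le\eps$.
\end{itemize}

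\begin{prop}\label{step2}
Let $N$ be large, and let $x_j$ be a well of generation $j$. Then $V\le2$ and $V(0)>0$. Moreover, there are two wells of generation $j+1$ in $x_j+\rho^jB_1(z_0)$, at distance at least $N\ell\rho^j/10$ from each other.
\end{prop}

\begin{proof}
Write $V^0=V1_{B_3}$ and $V^1=V-V^0$. Then
\[
k*V=\tilde k*V^1+e^{-N}\!\int V\ \text{ in }B_3,\qquad k*V=\tilde k*V^0+e^{-N}\!\int V\ \text{ in }B_3(z_0).
\]

\emph{Step 1.} We determine the shape of $V^0$. Evaluating the equation at the maxima of $V^0$ and $V^1$, we get $V^0\le2$ and $V^1\le CN\ell$. Hence
\[
h-k*V=|x|^2-1+O(N^2\ell^2)=|x|^2-1+o(\ell')\quad\text{in }B_3.
\]
We claim that
\begin{equation}\label{cap}
(1-|x|^2-5\ell')_+\le V^0\le(1-|x|^2+5\ell')_+.
\end{equation}
Let $V^0(x)>0$, and let $y$ maximize $V^0(y)-|y-x|^2/\ell'$. Then $V^0(y)>0$ and $J'V^0(y)\le C\ell^2N^{-19}/\ell'=o(\ell')$. So the equation gives $V^0(y)\le1-|y|^2+\ell'$, and
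\[
V^0(x)\le1-|x|^2+\ell'+4|x-y|-|x-y|^2/\ell'\le1-|x|^2+5\ell'.
\]
Similarly, at a negative minimum of $V^0-(1-|x|^2-5\ell')$ we would have $J'V^0\ge-o(\ell')$, and the equation would give $V^0\ge1-|x|^2-\ell'$ there. This proves \eqref{cap}.

\emph{Step 2.} We compute the right hand side in the shallow well, near the centers. Set $U(x)=V^1(z_0+x)$ and $H(x)=(h-k*V)(z_0+x)$. Then
\begin{equation}\label{U}
\min(H+U-J'U,\ U)=0\quad\text{in }B_3.
\end{equation}
With $W=\omega*V^0$, we have
\begin{equation}\label{Hdef}
\begin{split}
H(x)={}&h(z_0+x)-\sum r\bigl(W(x+\zeta^+)+W(x+\zeta^-)\bigr)\\
&-\eta\int(100-|x-y|^2)V^0(y)\,dy-e^{-N}\!\int V.
\end{split}
\end{equation}
By \eqref{cap} and (F3), the smooth function $W$ vanishes outside $B_{1+\ell/10}$ and solves
\[
J'W-W=\omega*(h-k*V)\quad\text{in }B_{1-\ell/10}.
\]

Let $c$ be a center and $x\in B_{\ell/10}(c)$. For each wall we have $|x_i-\gamma|\ge\ell/3$, and by \eqref{caps}
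\[
|x+\zeta^\pm|=1\pm(x_i-\gamma)+o(\ell).
\]
So $W(x+\zeta^\pm)=0$ for the inactive sign. Let $\zeta$, $p$, $\pi$ and $\sigma$ correspond to the active sign, and put $y=x+\zeta$.

For $t<\sigma$ we have $y+X_t\in B_{1-\ell/10}$. Indeed, $|X_t-\ell Z_te_1|<\ell/100$ and $|Z_t|\le N$. If $i\ge2$, the displacement $\ell Z_te_1$ changes $|y|$ only by $O(N^2\ell^2)$. If $i=1$, this displacement is zero or points into the ball until time $\sigma_\pm$. Dynkin's formula therefore gives
\[
W(y)=-\E\int_0^\sigma e^{-t}\,\omega*(h-k*V)(y+X_t)\,dt+\E\bigl[e^{-\sigma}W(y+X_\sigma)\bigr].
\]
The last term is negligible in $C^2$ as a function of $y$. To see this, note that $\sigma$ does not depend on $y$, and that $\E[e^{-\sigma_0}]$ is negligible. If $\sigma<\sigma_0$, then $i=1$ and $\sigma=\sigma_\pm$. In that case $|x_1-\gamma_1|\le2\ell/3$, so $|y+X_\sigma|\ge1+\ell/4$, where $W$ vanishes.

Inserting this in \eqref{Hdef} and recalling \eqref{occ}, we obtain in $B_{\ell/10}(c)$
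\begin{equation}\label{rep}
\begin{split}
H(x)={}&h(z_0+x)+a\sum\int h(x+p+z)\,d\pi(z)\\
&-\eta\int(100-|x-y|^2)V^0(y)\,dy+\mathcal E(x).
\end{split}
\end{equation}
Up to terms that are negligible in $C^2$, the error $\mathcal E$ equals $-a\sum\int\tilde k*V^1(x+p+z)\,d\pi(z)$. Therefore
\begin{equation}\label{err}
|\mathcal E|\le CN^2\ell^2\sup U+\rho^{21},\qquad\|\mathcal E\|_{C^2}\le C(\ell')^{-n-2}\int U+\rho^{21}.
\end{equation}

By (W1) and (W2), up to errors $O(\eta)$ in $C^1(B_3)$ we have $h(x)=|x|^2-b_1$ and $h(z_0+x)=|x-\xi|^2-b$. Let
\[
\Xi=b-b_*+(T-1)(b_1-1-b_*).
\]
This number does not depend on the center, and $|\Xi|\le3\eps/2$ by (W3). Using \eqref{caps} and \eqref{bstar}, formula \eqref{rep} becomes
\begin{equation}\label{model2}
H(x)=T|x-c|^2-2\xi\cdot x+F(c)-F_0-2\eps-\Xi-T\rho^2b_*+\mathcal E(x)+O(\eta),
\end{equation}
where the last error is measured in $C^1(B_{\ell/10}(c))$.

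\emph{Step 3.} We bound $H$ away from the centers. Let $d$ be the distance to the set of centers, so that $|x|\le d+CN\ell$ and $|x_1-\gamma_1|\le d+\ell$. By \eqref{cap} and \eqref{caps}, for each wall
\[
W(x+\zeta^+)+W(x+\zeta^-)\le2|x_i-\gamma|+C\ell'.
\]
We have $aN_1\ell'=o(\ell^2)$, and $r=a(1+o(1))$ for the first wall. Also $a\sum|x-\gamma e_i|^2=o(d^2+\ell^2)$. So \eqref{Hdef} gives
\[
H\ge F-b-o(d^2+\ell^2)\ge d^2-o(d^2+\ell^2)\quad\text{in }B_3.
\]
In the last inequality we used \eqref{values} and $b=F_0+o(\ell^2)$. Thus $H\ge d^2/2$ where $d\ge\ell/10$.

\emph{Step 4.} We show that $U$ splits into isolated pieces, and that $\mathcal E$ is very small. By Step 3, \eqref{model2} and \eqref{err},
\[
H\ge\tfrac12d^2-\tfrac98\rho^2-CN^2\ell^2\sup U\quad\text{in }B_3.
\]
Evaluating \eqref{U} at the maximum of $U$, we get $\sup U\le2\rho^2$. Hence $H\ge\frac12d^2-\frac54\rho^2$. Let $\mathcal Z$ be the set of centers divided by $\rho$. By \eqref{bar2} and \eqref{scale}, the function $\rho^{2+2s}\Psi_{\mathcal Z}(x/\rho)$ is a strict supersolution of \eqref{U}. Consequently
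\begin{equation}\label{split}
U(x)\le\rho^{2+2s}\,\Psi_{\mathcal Z}(x/\rho).
\end{equation}
In particular $\int U\le CN^n\rho^{n+2}$. Since $\rho/\ell'=\rho^{1/3}N^2$, $N^3\le\rho^{-1/10}$ and $n>90$, estimate \eqref{err} gives
\begin{equation}\label{tiny}
\|\mathcal E\|_{C^2}\le C(\rho^{1/3}N^3)^n+\rho^{21}\le C\rho^{21}.
\end{equation}

\emph{Step 5.} We select the new wells. Since $2\eps+\Xi\in[\eps/2,7\eps/2]$, there is $\nu$ with $|\nu_2|\ge N/10$ and
\begin{equation}\label{digit}
|\theta(\nu)-2\eps-\Xi|\le4\eps N^{1-n}\le4\eps\rho^{3-\vartheta}=o(\rho^2\eps).
\end{equation}
The same holds for $-\nu$. We show that $\nu$ gives a well of generation $j+1$; the argument for $-\nu$ is identical.

By \eqref{split}, $U$ is a sum of pieces supported in the balls $B_{1.9\rho}(c)$. Let $U_\nu$ be the sum of the two pieces at $c^-_\nu$ and $c_\nu^+=c^-_\nu+\ell e_1$. Apart from the term $e^{-N}\chi$ in $L_{1,0}$, the jumps of $J'$ are $O(\rho)$ or $\pm\ell e_1+O(\rho)$. So, in the balls $B_{4\rho}(c_\nu^\pm)$, the other pieces contribute to $J'U$ a function that is negligible in $C^2$. We absorb it into $H$ and $\mathcal E$. Then $U_\nu$ solves \eqref{U} in these two balls, and \eqref{tiny} still holds.

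Let $m=\int V^0$ and $T'=T+\eta m\in[1,2]$. By \eqref{cap}, $m$ is bounded below by a positive constant. We differentiate \eqref{rep} twice and use (W1). This gives
\begin{equation}\label{hess}
|D^2H-2T'\Id|\le T\eta+C\rho^{21}\le T'\eta,
\end{equation}
because $\eta^2=\rho^{16}$. This is the purpose of the term $\eta\chi_1$ in the kernel: it keeps the errors in the Hessian from accumulating.

By \eqref{model2}, $H$ has critical points $x^\pm=c_\nu^\pm+\xi/T+O(\eta)$. Define
\[
\tilde V(x)=\frac{U_\nu(x^-+\rho x)}{T'\rho^{2+2s}},\qquad\tilde h(x)=\frac{H(x^-+\rho x)}{T'\rho^2}.
\]
The function $\tilde V$ vanishes outside $B_2\cup B_2(z_0)$. Since $\kappa=\rho^{2s}$, by \eqref{scale} it solves \eqref{P} in $G$ with the function $\tilde h$. Property (W1) is \eqref{hess}. Property (W2) holds because $(x^+-x^-)/\rho=z_0+O(\rho^7)$. Finally, by \eqref{model2}, \eqref{values} and \eqref{digit},
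\[
-H(x^+)=T\rho^2b_*+o(\rho^2\eps),\qquad H(x^+)-H(x^-)=T\rho^2+O(\rho^6).
\]
As $T/T'=1+O(\eta)$, this gives (W3). Hence $x_j+\rho^j(z_0+x^-)$ is a well of generation $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix $N$ large and let $\mathcal Z=\{0,z_0\}$. Choose a smooth $h_0\ge\frac12\dist(\cdot,\mathcal Z)^2-\frac54$ which equals $|x|^2-1-b_*$ in $B_4$, equals $|x-z_0|^2-b_*$ in $B_4(z_0)$, and equals $|x|^2-1$ outside a compact set. By \eqref{bar2},
\[
L\Psi_{\mathcal Z}\le J\Psi_{\mathcal Z}-\kappa\Psi_{\mathcal Z}+2\kappa\le h_0-\tfrac18.
\]
Apply Lemma \ref{base} with $\psi=\Psi_{\mathcal Z}$ and $\delta$ small. For every $\varphi\in\mathcal U$, the critical point of $h$ near the origin is a well of generation zero. Proposition \ref{step2} then gives a binary tree of wells. Since $2\rho^{2s}\le1$, it satisfies the hypotheses of Lemma \ref{tree} with $P=2$ and $M=2\ell/\rho$. Hence the wild points form a set of dimension at least $\log2/\log(1/\rho)>0$.
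\end{proof}

\begin{thebibliography}{CRS17}

\bibitem[AR20]{AR} N. Abatangelo, X. Ros-Oton, \emph{Obstacle problems for integro-differential operators: higher regularity of free boundaries}, Adv. Math. 360 (2020), 106931.

\bibitem[BD96]{BD} C. Bonatti, L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996), 357--396.

\bibitem[CRS17]{CRS} L. Caffarelli, X. Ros-Oton, J. Serra, \emph{Obstacle problems for integro-differential operators: regularity of solutions and free boundaries}, Invent. Math. 208 (2017), 1155--1211.

\bibitem[CSS08]{CSS} L. Caffarelli, S. Salsa, L. Silvestre, \emph{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. 171 (2008), 425--461.

\bibitem[CS09]{CS} L. Caffarelli, L. Silvestre, \emph{Regularity theory for fully nonlinear integro-differential equations}, Comm. Pure Appl. Math. 62 (2009), 597--638.

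\bibitem[CS11]{CS3} L. Caffarelli, L. Silvestre, \emph{The Evans--Krylov theorem for nonlocal fully nonlinear equations}, Ann. of Math. 174 (2011), 1163--1187.

\bibitem[CC24]{CC} M. Carducci, R. Colombo, \emph{Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian}, arXiv:2412.16066.

\bibitem[FR21]{FR21} X. Fern\'andez-Real, X. Ros-Oton, \emph{Free boundary regularity for almost every solution to the Signorini problem}, Arch. Ration. Mech. Anal. 240 (2021), 419--466.

\bibitem[FR24]{FR} X. Fern\'andez-Real, X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Progress in Mathematics 350, Birkh\"auser, 2024.

\bibitem[FT23]{FT} X. Fern\'andez-Real, C. Torres-Latorre, \emph{Generic regularity of free boundaries for the thin obstacle problem}, Adv. Math. 433 (2023), 109323.

\bibitem[Fer76]{Fer} S. Ferry, \emph{When $\varepsilon$-boundaries are manifolds}, Fund. Math. 90 (1976), 199--210.

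\bibitem[FRS20]{FRS} A. Figalli, X. Ros-Oton, J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.

\bibitem[Git79]{Git} J. C. Gittins, \emph{Bandit processes and dynamic allocation indices}, J. Roy. Statist. Soc. Ser. B 41 (1979), 148--177.

\bibitem[Kim26]{Kim} S. Kim, \emph{Generic regularity for the classical obstacle problem in dimension five}, arXiv:2611.39276.

\bibitem[Mon03]{Mon} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003), 359--389.

\bibitem[MY01]{MY} C. G. Moreira, J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001), 45--96.

\bibitem[PZ06]{PZ} D. Pavlica, L. Zaj\'i\v{c}ek, \emph{Morse--Sard theorem for d.c. functions and mappings on $\R^2$}, Indiana Univ. Math. J. 55 (2006), 1195--1207.

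\bibitem[RS19]{RS} X. Ros-Oton, J. Serra, \emph{The boundary Harnack principle for nonlocal elliptic operators in non-divergence form}, Potential Anal. 51 (2019), 315--331.

\bibitem[RW24]{RW} X. Ros-Oton, M. Weidner, \emph{Optimal regularity for nonlocal elliptic equations and free boundary problems}, arXiv:2403.07793.

\bibitem[Sch74]{Sch} D. G. Schaeffer, \emph{An example of generic regularity for a non-linear elliptic equation}, Arch. Ration. Mech. Anal. 57 (1974), 134--141.

\bibitem[Whi35]{Whi} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935), 514--517.

\end{thebibliography}
\end{document}
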